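\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dis}{\operatorname{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Soul Theorem in all dimensions]
{Soul Theorem for Open Nonnegatively Curved Alexandrov Spaces which are Topological Manifolds}
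\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an open nonnegatively curved Alexandrov space of any dimension which is a topological manifold is homeomorphic to the normal bundle of its soul. The normal cones at the points of the soul are all isometric, and the structure group of the bundle is their compact isometry group. If the space is topologically nice, then small metric neighborhoods of the soul are disk bundles and the space is homeomorphic to their interiors. This confirms a conjecture of Yamaguchi, and extends the $4$-dimensional theorem of Yamaguchi and Ge to all dimensions.
\end{abstract}
\maketitle

\section{Introduction}

An open Riemannian manifold of nonnegative curvature can be recovered from an infinitesimal neighborhood of a compact submanifold.

\begin{theorem}[Soul Theorem, \cite{CG1972}]\label{thm:CG}
A complete noncompact Riemannian manifold of nonnegative sectional curvature is diffeomorphic to the normal bundle of a compact totally convex submanifold.
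\end{theorem}

Call an Alexandrov space \emph{open} if it is complete, noncompact and has no boundary. Perelman constructed souls in such spaces.

\begin{theorem}[\cite{Per1991}]
An open Alexandrov space $X$ with $\curv\ge0$ admits a $1$-Lipschitz deformation retraction onto a compact totally convex subset $S$ without boundary.
\end{theorem}

He also showed that $X$ need not be a fiber bundle over $S$ \cite[6.4]{Per1991}, so some regularity is needed. One calls $X$ \emph{topologically regular} if its spaces of directions are homeomorphic to spheres, and \emph{topologically nice} if all its iterated spaces of directions are. In both cases $X$ is a topological manifold. By Kapovitch \cite{Kap2002}, noncollapsed limits of Riemannian manifolds with a lower curvature bound are topologically nice.

Dimension $3$ was treated by Shioya and Yamaguchi \cite{SY2000}. In dimension $4$, Yamaguchi and Ge proved the following.

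\begin{theorem}[\cite{Yam2002}, \cite{Ge2011}]\label{thm:4D}
A topologically regular open Alexandrov space $X^4$ with $\curv\ge 0$ is homeomorphic to an open disk bundle over its soul.
\end{theorem}

Yamaguchi conjectured \cite[\S15]{Yam2002} that, for a topologically nice $X$ of any dimension, a small closed metric neighborhood of $S$ is a disk bundle whose interior is homeomorphic to $X$. The closest results we know are those of Li and Rong \cite{LR2023}, which build on \cite{XLi2015}. They show that a topologically nice $X$ is a Euclidean bundle over $S$ if $S$ has codimension two, or if all normal directions at a regular point of $S$ are tangent to rays. We prove the analogue of Theorem \ref{thm:CG} with no restriction on dimension, codimension or rays, and under a weaker regularity hypothesis.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $X^n$ be an open Alexandrov space with $\curv\ge0$ which is a topological manifold, and let $S$ be a soul of codimension $k$. There are an Alexandrov space $L^{k-1}$ with $\curv\ge1$ and a fiber bundle $\nu(S)\to S$, with fiber the cone $C(L)$ and structure group $\Isom(L)$, such that:
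\begin{enumerate}[{\rm (1)}]
\item $T_pX=T_pS\times C(L)$ isometrically, for every $p\in S$;
\item for all small $\eps>0$ there is a homeomorphism from $\{v\in\nu(S):|v|\le\eps\}$ onto the closed $\eps$-neighborhood $\bar B(S,\eps)$, which is the identity on the zero section $S$ and carries $|v|$ to the distance from $S$;
\item the pair $(X,S)$ is homeomorphic to $(\nu(S),S)$.
\end{enumerate}
\end{theorem}

We call $\nu(S)$ the \emph{normal bundle} of $S$. Yamaguchi's conjecture follows.

\begin{cor}\label{cor:nice}
If $X^n$ is topologically nice, or if it is topologically regular and $n\le5$, then $L$ is homeomorphic to $\SS^{k-1}$. Hence $\bar B(S,\eps)$ is a closed disk bundle over $S$, and $X$ is homeomorphic to the corresponding open disk bundle.
\end{cor}

The bound $n\le5$ is optimal (cf.\ the example in \cite[\S15]{Yam2002}). Let $L$ be the round Poincar\'e homology sphere and $X=\TT^{n-4}\times C(L)$. For $n\ge6$ this space is topologically regular, by the double suspension theorem. Its fundamental group at infinity has torsion, so it is not an $\RR^4$-bundle over its soul $\TT^{n-4}$. Thus cone fibers cannot be avoided when Theorem \ref{thm:4D} is extended to all dimensions.

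We do not claim that the bundle projection is the Sharafutdinov retraction $P:X\to S$, and we neither use nor prove Perelman's conjecture that $P$ is a submetry. Instead we combine the $1$-Lipschitz property of $P$ with Alexander duality. This splits the tangent cones (Section \ref{sec:cones}) and leads to an estimate showing that the normal cone cannot jump at singular points of $S$ (Section \ref{sec:normal}). In Section \ref{sec:tube} we glue the resulting local product structures. In Section \ref{sec:proof} we pass from a neighborhood of $S$ to all of $X$.

\section{Construction of Soul}

We write $|xy|$ for distance, $\dis_A$ for the distance from a set $A$, and $B(A,r)=\{\dis_A<r\}$. In a Euclidean cone we write $0$ for the vertex, $\ip vw$ for the scalar product and $|v-w|$ for distance. By $\log_px\in T_pX$ we mean a vector of length $|px|$ tangent to a shortest path $[px]$. Nonnegative curvature gives
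\begin{equation}\label{eq:hinge}
|xy|\le|\log_px-\log_py|.
\end{equation}

Let $X$ be open with $\curv\ge0$, and let
$b(x)=\lim_{t\to\infty}[\dis(x,\partial B(x_0,t))-t]$
be the Busemann function of a point $x_0$. It is concave and has a compact maximum set $\Omega=\Omega(0)$. As long as $\partial\Omega(i)\ne\varnothing$, let $\Omega(i+1)$ be the maximum set of $\dis_{\partial\Omega(i)}$ on $\Omega(i)$. The dimension drops at each step, and the last set is the soul $S$. As in \cite{Ge2011}, the soul has \emph{type} $(s,m)$ if $\dim S=s$ and $\dim\Omega=m$. We put $\Int\Omega=\Omega\setminus\partial\Omega$ and $\Omega_t=\{x\in\Omega:\dis_{\partial\Omega}(x)\ge t\}$. A \emph{$b$-ray} is a ray along which $b$ decreases with unit speed.

\begin{prop}[\cite{Per1991}, \cite{Petr2007}, \cite{CaoG2010}]\label{prop:soul}
\leavevmode
\begin{enumerate}[{\rm (1)}]
\item The sets $\Omega(i)$ and the nonempty sets $\Omega_t$ are totally convex, and $X$ admits a $1$-Lipschitz deformation retraction onto each of them.
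\item For closed nonempty $A\subset\Omega$, the function $\dis_A$ has no critical point in $X\setminus\Omega$.
\item A $b$-ray from $p\in\Omega$ makes an angle $\ge\pi/2$ with $\Sigma_p\Omega$. Every direction at $p$ makes an angle $\le\pi/2$ with some $b$-ray.
\end{enumerate}
\end{prop}

Parts (2) and (3) come from the formula $d_xb(\xi)=-\max_\eta\ip\xi\eta$, where $\eta$ runs over the directions of $b$-rays from $x$.

A \emph{homology $n$-manifold} is a Euclidean neighborhood retract $Y$ with the local integral homology of $\RR^n$. Factors of homology manifolds are homology manifolds, and those of dimension $\le2$ are manifolds. For closed $Z\subset Y$ we have Alexander duality $H_i(Y,Y\setminus Z)\cong H_c^{n-i}(Z)$, with \v Cech cohomology on the right. It holds over $\ZZ_2$, and with any coefficients if $Y$ is orientable. We also use the following standard facts.

\begin{prop}\label{prop:facts}
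Let $Y^d$ be a connected Alexandrov space, $d\ge1$.
\begin{enumerate}[{\rm (1)}]
\item The regular points form a convex set of full measure. Tangent cones at interior points of a shortest path are isometric. For each $p$, almost every point is interior to a shortest path from $p$ \cite{OS1994,Petr1998}.
\item $Y$ is locally homeomorphic to its tangent cones. If $\curv\ge1$ and $\partial Y\ne\varnothing$, then $Y$ is contractible. If $Y$ is compact and $\partial Y=\varnothing$, then $H_d(Y;\ZZ_2)=\ZZ_2$ \cite{Per1991,GP1993}. Hence the boundary points are exactly the points with vanishing local homology.
\item If $\partial Y=\varnothing$, then $H^d_c(Z)=0$ for every proper closed subset $Z$. (The manifold points form a connected set whose complement has smaller dimension.)
\item If $Y$ is compact and $\partial Y=\varnothing$, a $1$-Lipschitz map from $Y$ onto an Alexandrov space of the same dimension and volume is an isometry \cite{NLi2015}.
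\end{enumerate}
\end{prop}

We refer to \cite{BGP1992} for $(j,\delta)$-strainers; $\delta$ is always small in terms of the dimension. Call a distance map $F=(\dis_{A_1},\dots,\dis_{A_j})$ \emph{regular} at $x$ if $j=1$ and $x$ is not a critical point, or if there are points $b_i$ such that $(a_i,b_i)$ is a $(j,\delta)$-strainer at $x$ for all nearest points $a_i\in A_i$. These are special cases of Perelman's noncritical maps. An \emph{MCS space} is, inductively, a space locally homeomorphic to cones over compact MCS spaces of one dimension less.

\begin{theorem}[Fibration Theorem \cite{Per1991,Per1993}]
Near a regular point, a distance map $Y^d\to\RR^j$ is topologically the projection of a product whose fiber is an MCS space of dimension $d-j$. A proper regular map is a locally trivial bundle.
\end{theorem}

\begin{theorem}[Stability Theorem \cite{Per1991,Kap2007}]\label{thm:stab}
Let $(Y_i,y_i)\to(Y,y)$ be Alexandrov spaces of the same dimension with $\curv\ge0$. For large $i$ the following maps exist and converge to the identity in the Gromov--Hausdorff sense.
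\begin{enumerate}[{\rm (1)}]
\item Open embeddings $B(y,R)\to Y_i$ whose images contain $B(y_i,R-1)$.
\item Homeomorphisms $F^{-1}(v)\to F_i^{-1}(v)$, if $F_i\to F$ are distance maps from points and $F$ is regular along $F^{-1}(v)$.
\item Homeomorphisms, carrying $\dis_A$ to $\dis_{A_i}$, from $D=\{c_1\le\dis_A\le c_2,\ \dis_y\le R\}$ onto the corresponding subsets of $Y_i$. Here $A_i\to A$ are closed sets, $\dis_A$ is regular on $D$, and $(\dis_A,\dis_y)$ is regular on $D\cap\{\dis_y=R\}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Sie1972a}, see \cite[\S4]{Kap2007}}]\label{thm:def}
Let $W$ be an MCS space, and let $C\subset U\subset W\times\RR$ with $C$ compact and $U$ open. Let $\phi_i:U\to W\times\RR$ be open embeddings which preserve the last coordinate and converge to the inclusion. For large $i$, $\phi_i$ agrees on $C$ with a homeomorphism of $W\times\RR$ which is supported in $U$, preserves the last coordinate, and tends to the identity.
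\end{theorem}

\section{Splitting of cones}\label{sec:cones}

Let $K^n=C(\Sigma)$ be a cone with $\curv\ge0$. Let $T=C(A)$ be a closed convex subcone without boundary, of dimension $s\ge1$ and codimension $k\ge1$. Its \emph{normal cone} is the convex subcone
$$N=C(L)=\{v\in K:\ip vt\le0\text{ for all }t\in T\}.$$
We need the following theorem of Rong and Wang, stated here for cones.

\begin{theorem}[{\cite[Theorem A]{RW2021}}]\label{thm:RW}
We have $\dim N\le k$. If $\dim N=k$ and $\partial N=\varnothing$, then $K=(\hat T\times\hat N)/\Gamma$, $T=\hat T/\Gamma$ and $N=\hat N/\Gamma$. Here $\Gamma$ is a finite group acting effectively on each of the nonnegatively curved cones $\hat T$, $\hat N$ by isometries fixing the vertex.
\end{theorem}

\begin{lemma}\label{lem:join}
If $K$ is a homology manifold and $H^k_c(N;\ZZ_2)\ne0$, then $K=T\times N$.
\end{lemma}

\begin{proof}
If $s=1$, then $T$ is a line and the splitting theorem applies. Let $s\ge2$. The hypothesis and Theorem \ref{thm:RW} give $\dim N=k$. Since $L$ is not acyclic, $\partial N=\varnothing$. If $k=1$, then $N$ is a line and $K=K'\times N$. Here $T\subset K'$ and $H_c^s(T;\ZZ_2)\neq0$, so $T=K'$ by Proposition \ref{prop:facts}(3).

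Let $s,k\ge2$ and write $K=(\hat T\times\hat N)/\Gamma$, $\hat T=C(\hat A)$. Choose an open Euclidean ball $U\subset\hat N$ disjoint from its nontrivial translates. Then $\hat T\times U$ is an open subset of $K$ which meets $N$ in $U$. In particular $\hat A$ is a homology manifold with the homology of $\SS^{s-1}$. The map $H^k_c(U)\to H^k_c(N)$ is onto, so by duality
$$H_s(\hat T\times U,(\hat T\setminus0)\times U)\to H_s(K,K\setminus N)$$
is onto. Contracting the second factor, we see that $H_{s-1}(\hat A)\to H_{s-1}(A)$ is onto, over every field.

Suppose $|\Gamma|>1$, and let $\ell$ be its least prime divisor. If $\ell$ is odd, then $\Gamma$ preserves the orientation of $\hat A$, so $H_{s-1}(A;\mathbb Q)\neq0$. Thus $H_{s-1}(A;\ZZ_\ell)\ne0$, whether $\ell$ is odd or $\ell=2$. By Proposition \ref{prop:facts}(3), this group injects into the local homology at a generic point of $A$. There the fundamental class of $\hat A$ maps to $|\Gamma|$ times a generator, which is zero. This contradicts surjectivity.
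\end{proof}

\begin{lemma}\label{lem:retract}
If $K$ is a homology manifold and $P:K\to T$ is a $1$-Lipschitz retraction, then $K=T\times N$ and $P^{-1}(0)=N$.
\end{lemma}

\begin{proof}
Put $Z=P^{-1}(0)$. For $z\in Z$ and $t\in T$ we have $|z-t|\ge|t|$, that is, $2\ip zt\le|z|^2$. Scaling $t$ shows that $Z\subset N$. Over $\ZZ_2$, the composition
$$H_s(T,T\setminus0)\to H_s(K,K\setminus N)\to H_s(K,K\setminus Z)\xrightarrow{P_*}H_s(T,T\setminus0)$$
is the identity of $\ZZ_2$. By duality, $H^k_c(N)\ne0$ and $H^k_c(Z)\ne0$. Lemma \ref{lem:join} gives $K=T\times N$, and Proposition \ref{prop:facts}(3) gives $Z=N$.
\end{proof}

The next lemma will replace topological niceness in Section \ref{sec:proof}. Its proof uses dual convex sets, as in \cite{GG1987}.

\begin{lemma}\label{lem:diam}
Let $\curv\Sigma\ge1$ and $d=\dim\Sigma\ge2$, and let $C(\Sigma)$ be a homology manifold.
\begin{enumerate}[{\rm (1)}]
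\item If $\diam\Sigma\ge\pi/2$, then $\Sigma$ is simply connected.
\item If $\max\dis_a\ge\pi/2$ and the space of directions $\Sigma_a$ is not simply connected, then $\Sigma\setminus a$ is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $A\subset\Sigma$ is closed and convex, that $L=\{\dis_A\ge\pi/2\}$ is nonempty, and that $\dis_A$ has no critical point outside $A\cup L$. By the Fibration Theorem, $\Sigma\setminus(A\cup L)$ is a product with an interval. Since $A$ and $L$ are neighborhood retracts, it follows that
\begin{equation}\label{eq:dual}
\Sigma\setminus L\simeq A,\qquad\Sigma\setminus A\simeq L.
\end{equation}
If $A$ is contractible, then $L$ is acyclic by duality, and hence contractible by Proposition \ref{prop:facts}(2).

(1) If $\diam\Sigma>\pi/2$, then $\Sigma$ is a topological suspension \cite{Per1991}. It is simply connected because $H_1(\Sigma)=0$.

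If $\diam\Sigma=\pi/2$, choose nonempty sets with $L=\{\dis_A\ge\pi/2\}$ and $A=\{\dis_L\ge\pi/2\}$. They are convex. At $x\notin A\cup L$, the comparison angle between nearest points of $A$ and of $L$ exceeds $\pi/2$. So \eqref{eq:dual} holds. If $A$ is contractible, then $\Sigma$ is the union of two contractible open sets. Their intersection is connected, as $H_1(\Sigma)=0$, and we are done. Otherwise $A$ has positive dimension and no boundary. By \eqref{eq:dual} and duality, Lemma \ref{lem:join} applies. So $\Sigma$ is the join of the connected spaces $A$ and $L$, and is simply connected.

(2) If $d=2$, then $\Sigma\cong\SS^2$. If $d\ge3$, then $\diam\Sigma_a<\pi/2$ by (1). Choose $c$ with $|ac|=\pi/2$, and let $0<|ax|<\pi/2$. Hinge comparison at $a$ gives $|xc|<\pi/2$, so $\tilde\angle axc>\pi/2$. Thus \eqref{eq:dual} holds with $A=\{a\}$, and $\Sigma\setminus a$ is contractible.
\end{proof}

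\section{Normal cones along the soul}\label{sec:normal}

In this section and the next, $X^n$ is a topological manifold with $\curv\ge0$. The set $S\subset X$ is any compact totally convex subset without boundary, of dimension $s\ge1$ and codimension $k\ge1$, which admits a $1$-Lipschitz retraction $P:X\to S$.

A \emph{blow-up} is a limit $(Y,T,o)$ of $(r_i^{-1}X,r_i^{-1}S,p_i)$ with $p_i\in S$ and $r_i\to0$. By volume comparison, neither sequence collapses. By stability, $Y$ is a manifold and $\partial T=\varnothing$. The maps $P$ subconverge to a $1$-Lipschitz retraction $Y\to T$.

A blow-up is \emph{conical} if $Y$ is a cone with vertex $o$ and $T$ is a subcone. In this case $Y=T\times C(L)$ by Lemma \ref{lem:retract}, and we call $L$ the \emph{normal link}. In particular $T_pX=T_pS\times C(L_p)$ for each $p\in S$. We write $w=(w^\top,w^\perp)$ in this splitting. We write $L\preceq L'$ if there is a noncontracting map $L\to L'$.

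\begin{lemma}\label{lem:mono}
Let $L,L'$ be the normal links of conical blow-ups with the same base points $p_i$ and with scales $r_i\ge r_i'$. Then $L\preceq L'$.
\end{lemma}

\begin{proof}
Shortest paths from $q\in S$ to $p_i$ lie in $S$. By the splitting of $T_qX$, the gradients of $\dis_{p_i}^2/2$ in $X$ and in $S$ therefore agree at $q$. So the gradient flow preserves $S$. At time $\log(r_i/r_i')$ it is $(r_i/r_i')$-Lipschitz \cite{Petr2007}. In the limit we obtain a $1$-Lipschitz map $\Phi:(Y',T')\to(Y,T)$.

Shortest paths from $p_i$ are gradient curves, so each $y\in Y$ has a preimage $y'$ with $|y'|=|y|$. If $y\in L$, then $\dis_{T'}(y')\ge\dis_T(y)=1=|y'|$, whence $y'\in L'$. The map $y\mapsto y'$ is noncontracting.
\end{proof}

The next lemma is the key estimate.

\begin{lemma}\label{lem:key}
Let $p\in S$ and $\eps>0$. If $x$ is close enough to $p$ and $w=\log_px$, then there is $y\in P^{-1}(p)$ with
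$$|xy|^2\le|xp|^2-(1-\eps)|w^\perp|^2.$$
\end{lemma}

\begin{proof}
Choose finitely many points $a_i\in S$ whose directions form a $\pi/3$-net in $\Sigma_pS$. Let $y\in P^{-1}(p)$ and $v=\log_py$. Since $|a_iy|\ge|a_ip|$, inequality \eqref{eq:hinge} gives $2\ip{\log_pa_i}{v^\top}\le|v|^2$. Hence
\begin{equation}\label{eq:second}
|v^\top|\le C|v|^2,\qquad C=1/\min_i|pa_i|.
\end{equation}

Next we claim that, as $r\to0$, every $u\in C(L_p)$ is a limit of points of $r^{-1}P^{-1}(p)$. Let $P_\infty$ be a subsequential limit of $P$, and let $D$ be a small closed ball about $0$ in $T_pS$. By Lemma \ref{lem:retract}, the maps $t\mapsto P_\infty(t,\lambda u)$, $0\le\lambda\le1$, are maps of pairs $(D,\partial D)\to(T_pS,T_pS\setminus0)$. For $\lambda=0$ this is the inclusion, so for $\lambda=1$ it has mod $2$ degree one near $0$. Therefore all maps close to it cover a fixed neighborhood of $0$. Transport $P$ to the tangent cones by the stability embeddings for $X$ and $S$. For small $r$, it follows that $P$ takes the value $p$ on the image of $D\times\{u\}$. This proves the claim.

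By compactness of $L_p$, for any $\eta\in(0,1)$ and all $x$ close to $p$, there is thus $y\in P^{-1}(p)$ such that $v=\log_py$ satisfies $|v-(0,w^\perp)|\le\eta|w^\perp|$. By \eqref{eq:hinge} and \eqref{eq:second},
\begin{align*}
|xy|^2&\le(|w^\top|+4C|w^\perp|^2)^2+\eta^2|w^\perp|^2\\
&\le|w|^2-(1-\eta^2-8C|w|-16C^2|w|^2)|w^\perp|^2.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:const}
The spaces $L_p$, $p\in S$, are all isometric to one space $L$.
\end{prop}

\begin{proof}
For almost every pair $p,q\in S$, both points are regular in $S$, and $[pq]$ extends as a shortest path past $p$, and also past $q$. Then $T_pX$ and $T_qX$ are both isometric to the tangent cone at the midpoint. Cancelling $\RR^s$, we find that $L_q$ is isometric to a fixed $L$ for almost every $q$.

Now fix any $p\in S$ and take such points $q_i\to p$. Apply Lemma \ref{lem:mono} at $q_i$, with $r_i\gg|pq_i|$ and with $r_i'$ very small. This gives $L_p\preceq L$. It suffices to prove $\vol L_p\ge\vol L$. Indeed, the noncontracting map then has dense image, and Proposition \ref{prop:facts}(4) applies to the extension of its inverse.

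Let $V$, $V_p$, $V_p^\top$ and $\omega_s$ be the volumes of the unit balls in $C(L)$, $C(L_p)$, $T_pS$ and $\RR^s$. Fix $\eps,\lambda\in(0,1)$ and a small $R>0$. Let $G$ be the compact set of points $z\in[pa]$ with $|pz|=\lambda|pa|$, where $a\in S$ and $|pa|\le R$. By comparison,
$$\vol G\ge\lambda^s\vol(B(p,R)\cap S).$$

Let $|xz|<h$ with $z,a$ as above and $h$ small. Take $w$ and $y$ from Lemma \ref{lem:key}. Comparison gives
$$h^2\ge(1-\lambda)|xp|^2+\lambda|xa|^2-\lambda(1-\lambda)|pa|^2.$$
On the other hand $|xy|+|xa|\ge|ya|\ge|pa|$, so the Cauchy--Schwarz inequality gives
$$0\le(1-\lambda)|xy|^2+\lambda|xa|^2-\lambda(1-\lambda)|pa|^2.$$
Subtracting, we get $|w^\perp|\le ch$, where $c=((1-\lambda)(1-\eps))^{-1/2}$. Since $\log_p$ is noncontracting,
\begin{equation}\label{eq:upper}
\vol B(G,h)\le V_p^\top(\lambda R+h)^s\cdot V_p(ch)^k.
\end{equation}

For a lower bound, fix $J>1$. Fubini's theorem and Bishop's inequality in $S$ give
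$$\int_G\vol\big(B(q,Jh)\cap B(G,h)\big)\,dq\le\omega_s((J+1)h)^s\vol B(G,h).$$
Almost every $q\in G$ is a density point of $G$ with $T_qX=\RR^s\times C(L)$. At such a point, convergence of volume shows that the integrand is at least $(\omega_s(J-1)^sV-o(1))h^n$. Apply Fatou's lemma and let $J\to\infty$. We obtain
$$\liminf_{h\to0}h^{-k}\vol B(G,h)\ge V\vol G.$$
Together with \eqref{eq:upper}, this yields $V\vol(B(p,R)\cap S)\le c^kV_pV_p^\top R^s$. Letting $R\to0$ and then $\eps,\lambda\to0$, we get $V\le V_p$.
\end{proof}

From now on $N=C(L)$.

\begin{theorem}\label{thm:blowup}
Every blow-up $(Y,T)$ is isometric to $(T\times N,T\times0)$, by an isometry which is the identity on $T$.
\end{theorem}

\begin{proof}
Let $t\in T$ be the limit of points $q_i\in S$, and assume that $q_i\to p$ in $S$. By a diagonal argument, the following are conical blow-ups at $q_i$, in order of decreasing scale: $T_pX$, the asymptotic cone of $Y$, the tangent cone $T_tY$, and a limit of the cones $T_{q_i}X$. So their normal links satisfy $L\preceq L_\infty\preceq L_t\preceq L$. A noncontracting self-map of a compact metric space is a surjective isometry. Hence $L_\infty$ and $L_t$ are isometric to $L$. We identify $L_\infty=L$.

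For $\eta\in L$, choose a ray $\gamma$ from $o$ representing $\eta$, and put $\beta_\eta(y)=\lim(\tau-|y\gamma(\tau)|)$. This function is convex and $1$-Lipschitz, and its blow-down on the asymptotic cone is $\ip\cdot\eta$. So it grows sublinearly on $T$. Every direction in $T$ is tangent to an infinite quasigeodesic of $T$, along which $\beta_\eta$ is convex \cite{Petr2007}. It follows that $\beta_\eta=0$ on $T$. If $\beta_\eta$ has slope one along a ray from $y$ with direction $\xi$, then \eqref{eq:hinge} gives
\begin{equation}\label{eq:bus}
\beta_\eta(y')\ge\beta_\eta(y)+\ip\xi{\log_yy'}.
\end{equation}

For each $t\in T$, choose a ray $\gamma_{t,\eta}$ from $t$ on which $\beta_\eta$ has slope one. It represents $\eta$ at infinity, and $\dis_T(\gamma_{t,\eta}(\tau))=\tau$. The map $\eta\mapsto\gamma_{t,\eta}'(0)$ is a noncontracting map $L\to L_t$, hence a surjective isometry. We use it to identify $L_t=L$. Define
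$$\Psi:T\times N\to Y,\qquad\Psi(t,\tau\eta)=\gamma_{t,\eta}(\tau).$$
This map is onto, since a shortest path from $T$ to a given point starts in a normal direction. Moreover
\begin{equation}\label{eq:lin}
\beta_\eta(\Psi(t,v))=\ip v\eta.
\end{equation}
Here $\ge$ follows from \eqref{eq:bus}, and $\le$ follows from convexity and the slope at infinity.

Fix $(t,v)$ and $(t',v')$. Put $y_\lambda=\Psi(t,\lambda v)$, $y'_\lambda=\Psi(t',\lambda v')$ and $f(\lambda)=|y_\lambda y_\lambda'|^2/2$. Apply the first variation formula to the backward motion along the two rays. By \eqref{eq:bus} and \eqref{eq:lin}, for almost all $\lambda$,
$$f'(\lambda)\ge-\ip{\dot y_\lambda}{\log_{y_\lambda}y'_\lambda}-\ip{\dot y'_\lambda}{\log_{y'_\lambda}y_\lambda}\ge\lambda|v-v'|^2.$$
Thus $|y_1y_1'|^2\ge|tt'|^2+|v-v'|^2$. So $\Psi$ is bijective and $\Psi^{-1}$ is $1$-Lipschitz.

For $v=0$ we have equality, by \eqref{eq:hinge} at $t'$. Hence $\Psi^{-1}$ takes $[ty_1']$ to a shortest path from $(t,0)$ to $(t',v')$, and $\dis_T$ is linear along $[ty_1']$. Therefore $w=\log_ty_1'$ has $|w^\perp|=|v'|$ and $|w^\top|=|tt'|$. By \eqref{eq:bus} and \eqref{eq:lin}, $\ip{w^\perp}\eta\le\ip{v'}\eta$ for all $\eta$. This forces $w^\perp=v'$. For arbitrary $v$, inequality \eqref{eq:hinge} at $t$ now gives $|y_1y_1'|^2\le|tt'|^2+|v-v'|^2$.
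\end{proof}

\section{Tubular neighborhood of the soul}\label{sec:tube}

\begin{theorem}\label{thm:tube}
Under the assumptions of Section \ref{sec:normal}, there is a bundle $\nu(S)$ for which parts {\rm(1)} and {\rm(2)} of Theorem \ref{thm:main} hold.
\end{theorem}

\begin{proof}
Part (1) is Proposition \ref{prop:const}. For (2) we adapt Perelman's gluing argument \cite[\S4]{Kap2007}, using all small scales at once. The group $G=\Isom(L)$ is a compact Lie group \cite{FY1994}; give it a bi-invariant metric.

{\it Step 1. Charts.} For each $r=2^{-i}$, $i\ge1$, choose a maximal $r$-separated subset of $S$. Enumerate the resulting pairs as $(p_\alpha,r_\alpha)$, so that $r_\alpha\to0$. Put
$$U_\alpha(c)=(B(p_\alpha,cr_\alpha)\cap S)\times(r_\alpha/c,cr_\alpha)\subset S\times(0,\infty).$$
The sets $U_\alpha(2)$ cover $S\times(0,1/2]$. By volume comparison, each $U_\alpha(5)$ meets boundedly many others. So we can color the indices with finitely many colors such that the sets $U_\alpha(5)$ of one color are disjoint. We discard finitely many indices whenever necessary.

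Regard $U_\alpha(5)\times L$ as a subset of $S\times N$ via $(q,r,\eta)\mapsto(q,r\eta)$. Call a family of open embeddings $\theta_\alpha:U_\alpha(5)\times L\to X$ \emph{standard} if $\dis_S\theta_\alpha(q,r,\eta)=r$, and if $\theta_\alpha$, extended by the identity on $B(p_\alpha,5r_\alpha)\cap S$, distorts distances by $o(r_\alpha)$.

Standard families exist. Indeed, by Theorem \ref{thm:blowup}, every sequence of indices has a subsequence along which $(r_\alpha^{-1}X,p_\alpha)$ converges to some $T\times N$. There $\dis_T$ is regular off $T$, and $(\dis_T,\dis_o)$ is regular on $\{1/6\le\dis_T\le6,\ \dis_o=R\}$ for large $R$. Theorem \ref{thm:stab}(3) for $X$ and Theorem \ref{thm:stab}(1) for $S$ give the embeddings along this subsequence. So the infimum of the possible distortions is $o(r_\alpha)$.

Any limit of a standard family preserves distances, including distances to points of $T$. It therefore has the form $(t,r,\eta)\mapsto(t,r\,g\eta)$ with $g\in G$. We get three consequences.
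\begin{enumerate}[(a)]
\item On overlaps, $\theta_\alpha(z,\eta)$ is $o(r_\alpha)$-close to $\theta_\beta(z,g_{\beta\alpha}\eta)$ for some constants $g_{\beta\alpha}\in G$.
\item If $\theta_\alpha(z,\eta)=\theta_\beta(z',\eta')$, then $z$ and $z'$ are $o(r_\alpha)$-close.
\item For $c<c'\le 5$, a point which is $o(r_\alpha)$-close to $\theta_\alpha(U_\alpha(c)\times L)$ lies in $\theta_\alpha(U_\alpha(c')\times L)$. To see this, lift a short path through the open embedding $\theta_\alpha$.
\end{enumerate}

{\it Step 2. Gluing.} We modify the family, one color at a time, so that for some $c\in(3,4]$ the charts already treated satisfy
\begin{equation}\label{eq:cocycle}
\theta_\beta(z,\eta)=\theta_\gamma(z,h_{\gamma\beta}(z)\eta),\qquad z\in U_\beta(c)\cap U_\gamma(c),
\end{equation}
with continuous $G$-valued maps $h_{\gamma\beta}$. For the first color there is nothing to do.

Assume \eqref{eq:cocycle}, and let $V(c)$ be the union of the treated sets $U_\beta(c)$. The cocycle $h_{\gamma\beta}$ defines a principal $G$-bundle $\mathcal P$ over $V(c)$, and the charts define a map $\Theta:\mathcal P\times_GL\to X$. Fix $3<c''<c'<c$. By (b), two points over $V(c')$ with the same image lie in a common chart. So $\Theta$ is an open embedding over $V(c')$.

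Let $\alpha$ have the next color. By (a), the constants $g_{\beta\alpha}$ define local sections of $\mathcal P$ which are $o(1)$-close to each other. Average them, using a partition of unity and the center of mass in the fibers. This gives a section over $U_\alpha(5)\cap V(c')$. Through $\Theta$ it defines an embedding $\theta_\alpha'$ of $(U_\alpha(5)\cap V(c'))\times L$, which is $o(r_\alpha)$-close to $\theta_\alpha$ and compatible with the treated charts.

By (c), $\theta_\alpha^{-1}\theta_\alpha'$ is defined over $U_\alpha(9/2)\cap V(c')$, and it preserves $r$. By Theorem \ref{thm:def}, it agrees over $U_\alpha(4)\cap V(c'')$ with an $r$-preserving homeomorphism $\psi_\alpha$ of $U_\alpha(5)\times L$ which is $o(r_\alpha)$-close to the identity. To check this estimate, it suffices to consider subsequences along which the rescaled $S$ and the boundedly many relevant sets $U_\beta$ converge. Stability then transfers the problem to the fixed space $T\times L\times\RR$, and the gap between $c''$ and $c'$ lets us use fixed sets $C\subset U$.

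Replace $\theta_\alpha$ by $\theta_\alpha\psi_\alpha$. The family is still standard, and \eqref{eq:cocycle} holds with $c''$ for one more color.

{\it Step 3.} After the last color we have, for small $\eps$, an $L$-bundle $\mathcal E\to S\times(0,\eps]$ with group $G$, and an open embedding
\begin{equation}\label{eq:Theta}
\Theta:\mathcal E\to\bar B(S,\eps)\setminus S,\qquad\dis_S\circ\,\Theta=r.
\end{equation}
It is onto by (c) and Theorem \ref{thm:blowup}. The bundle $\mathcal E$ is the pullback of an $L$-bundle over $S$. Let $\nu(S)$ be the associated $N$-bundle, so that $\mathcal E=\{0<|v|\le\eps\}$. Since $\Theta$ maps the fiber over $(q,r)$ into $B(q,2r)$, it extends continuously by the identity on $S$. The extension is a continuous bijection of compact spaces, hence a homeomorphism.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Parts (1) and (2) follow from Theorem \ref{thm:tube} if $s\ge1$. If $S=\{p\}$, we take $\nu(S)=T_pX$, and they follow from the Fibration and Stability Theorems. In that case $\nu(S)\cong\RR^n$, by uniqueness of open cone neighborhoods \cite{Kwu1964}.

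The difficulty in (3) is that $\dis_S$ may have critical points in $\Omega\setminus S$. We distinguish cases by the type of the soul.

\subsection{Soul of the type $(s,m)$ with $s=m$}
\begin{proof}
Here $S=\Omega$. By Proposition \ref{prop:soul}(2), $\dis_S:X\setminus S\to(0,\infty)$ is a trivial bundle. Thus $(X,S)\cong(B(S,\eps),S)\cong(\nu(S),S)$. This case includes $k=1$.
\end{proof}

\subsection{Soul of the type $(s=n-2,\ m=n-1)$}
\begin{proof}
If $n=2$, then $X$ is a contractible surface, so $X\cong\RR^2$. Let $s\ge1$, and put $\ell=\max_\Omega\dis_{\partial\Omega}$, so that $S=\Omega_\ell$.

By Lemma \ref{lem:retract}, $\Int\Omega$ is a homology manifold. The mod $2$ fundamental class of $S$ is dual to a class in $H^1(\Int\Omega;\ZZ_2)=H^1(X;\ZZ_2)$. In a cover of degree at most two this class vanishes. There $S$ separates $\Int\Omega$, hence also $\Omega$. Each component of $\Omega\setminus S$ meets $\partial\Omega$, so $\partial\Omega$ is disconnected. A compact nonnegatively curved space with disconnected boundary is a metric product with an interval \cite{Wor2012}. So in this cover $\Omega=S_+\times[0,2\ell]$, and $S$ is the middle slice. In particular, in $X$ itself, $\dis_S$ has no critical point in $U\setminus S$, where $U=B(S,\ell)$. Hence $(U,S)\cong(\nu(S),S)$.

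We next find a homeomorphism $h$ of $X$, supported near $\partial\Omega$, with $h(\Omega)\subset U$. It suffices to work near $S_+=S_+\times0$ in the cover. Indeed, either the two ends of $\Omega$ can be treated separately in $X$, or the deck transformation interchanges them.

Theorem \ref{thm:tube} applies to $S_+$. Its normal link is a circle, of length at least $\pi$ by Proposition \ref{prop:soul}(3). In each blow-up along $S_+$, the set $\Omega$ converges to the product of $T$ with a ray of $N$. By averaging as in the proof of Theorem \ref{thm:tube}, we get a section $\sigma$ of the bundle $\mathcal E$ in \eqref{eq:Theta} such that $\Theta(\sigma(q,r))$ is $o(r)$-close to $(q,r)\in\Omega$.

Let $\mathcal A$ be the closed fiberwise $\pi/8$-neighborhood of $\sigma$. For small $\eps$ we have $\Theta^{-1}(\Omega)\subset\mathcal A$. Also $\Theta(\mathcal A)\subset U$, because the part over $(q,r)$ lies within $r/2$ of the point $(q,r)$, whose distance from $S$ is $\ell-r$. The pair $(\mathcal E,\sigma)$ is pulled back from $S_+$. So $\bar B(S_+,\eps)$ is a disk bundle whose structure group is generated by a reflection, and $\mathcal A$ is an invariant sector with its vertex removed. Choose a reflection-equivariant homeomorphism of the disk, fixed near the boundary, which pushes the closed sector into itself and off the vertex. Applying it in each fiber gives $h$.

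Now let $K\subset X$ be compact. The product structure of $X\setminus\Omega$ gives a homeomorphism, fixed near $\Omega$, which takes $K$ into $h^{-1}(U)$. Composing with $h$, we obtain a homeomorphism $g$, fixed near $S$, with $g(K)\subset U$. We may assume $K\supset\bar U$. After conjugating by a radial homeomorphism supported in $U$, we may also assume that $g$ fixes any prescribed compact subset of $U$.

Let $K_i$ exhaust $X$. Using such maps $g$, we construct inductively homeomorphisms $e_{i+1}=e_ig^{-1}$ of $X$ and compact sets $C_i\supset S$ exhausting $U$, with $e_0=\mathrm{id}$, $e_{i+1}=e_i$ on $C_i$ and $e_{i+1}(C_{i+1})\supset K_{i+1}$. Their limit is a homeomorphism $(U,S)\to(X,S)$.
\end{proof}

\subsection{Soul of the type $(s,m)$ with $s<m$ and $s\le n-3$}

Here $\partial\Omega\ne\varnothing$. The main point is to compute the fundamental group at infinity.

\begin{prop}\label{prop:pi1}
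In the universal cover of $X$, the complement of the preimage of $\Omega$ is simply connected.
\end{prop}

\begin{proof}
In this proof $X$, $\Omega$, $S$ denote the universal cover and the preimages. The lifted deformation retractions are proper, so $H^*_c(\Omega)=H_c^*(\Omega_t)=H_c^*(S)$. By duality, $X\setminus\Omega$ is connected. It suffices to extend every covering of $X\setminus\Omega$ to $X$.

Put $M=\Omega$ if $m\le n-2$, and $M=\partial\Omega$ if $m=n-1$. Let $\mu=\dim M\le n-2$. By a \emph{$j$-map} at $p\in\Omega$ we mean the distance map $F$ of a $(j,\delta)$-strainer at $p$ whose points lie in $\Omega$. If $p\in M$, then $j\le\mu$.

{\it Step 1. Local structure.} We recall a standard property of strainers \cite[\S5]{BGP1992}. Let $x\ne y$ be close to $p$, with $|F(x)-F(y)|\le\delta|xy|$. Suppose there is $z$ with
\begin{equation}\label{eq:ext}
|yz|\le|xy|,\qquad|xz|\ge(2-\delta)|xy|.
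\end{equation}
Then adding the pair $(x,z)$ gives a $(j+1,\varkappa(\delta))$-strainer at $y$, where $\varkappa(\delta)\to0$ as $\delta\to0$. For fixed $x$, such a $z$ exists for all $y$ near $x$, by convergence to the tangent cone. If $x,y\in\Omega$, we can take $z\in\Omega$.

In particular, for small $r$ the map $(F,\dis_p)$ is regular along
$$\Lambda_r=\{x\in X:F(x)=F(p),\ |px|=r\}.$$
By the Fibration Theorem, $p$ has a neighborhood $D\times c\Lambda_r$. Here $D$ is a small $j$-ball, $F$ is the projection to $D$, and $c\Lambda_r$ is the closed cone. Thus $\Lambda_r$ is a homology manifold with the homology of $\SS^{n-j-1}$. Likewise $p$ has a neighborhood $D\times c(\Lambda_r\cap\Omega)$ in $\Omega$. This product structure respects $\partial\Omega$, by Proposition \ref{prop:facts}(2).

A $\mu$-map at $p\in M$ is injective on $M$ near $p$. For $M=\Omega$ see \cite{BGP1992}. For $M=\partial\Omega$, the set $\Lambda_r\cap\Omega$ is finite and acyclic, hence a single point. So locally $(\Omega,\partial\Omega)\cong D\times([0,1),0)$.

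{\it Step 2. Every nonempty locally closed set $Z\subset M$ contains a point $p$ with a $j$-map which is bi-Lipschitz on $Z$ near $p$.} The constant $\delta$ can be taken as small as we wish.

Choose $\delta_0\ll\delta_1\ll\dots\ll\delta_{m+1}\le\delta$. Let $j$ be maximal such that some point of $Z$ is $(j,\delta_j)$-strained in $\Omega$, and restrict to a neighborhood of that point. Let $Z_l$ be the set of $x\in Z$ such that \eqref{eq:ext}, with $\delta_j$, has a solution $z\in\Omega$ for all $y\in\Omega$ with $0<|xy|<1/l$. These sets are closed in $Z$ and cover it. By Baire's theorem, one of them has an interior point $p$. By maximality of $j$, we have $|F(x)-F(y)|>\delta_j|xy|$ for distinct $x,y\in Z$ near $p$.

{\it Step 3. The branch set.} Let $\rho$ be a covering of $X\setminus M$. Let $Z$ be the closed set of points having no neighborhood $V$ such that $\rho$ is trivial over $V\setminus M$. Since $M$ separates no connected open set, $\rho$ extends uniquely to $X\setminus Z$. We claim:

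\smallskip
\noindent$(*)$ {\it Let $F$ be a $j$-map at $p\in Z$ which is injective on $Z$ near $p$. Then $\rho$ is nontrivial over $\Lambda_r$ for all small $r$, and $F$ maps each neighborhood of $p$ in $Z$ onto a neighborhood of $F(p)$.}
\smallskip

Take $D$ so small that $Z$ misses $D\times\Lambda_r$. For any point $z$ of the open cone, $c\Lambda_r\setminus z$ is connected and $\pi_1(\Lambda_r)\to\pi_1(c\Lambda_r\setminus z)$ is onto. This is clear for the vertex. For $z=(\lambda,\tau)$ with $0<\tau<1$, apply van Kampen's theorem to $\Lambda_r\times(\tau,1]$ and the contractible set $c\Lambda_r\setminus(\lambda\times[\tau,1])$, whose intersection is connected.

So a trivialization of $\rho$ over $D\times\Lambda_r$ would extend uniquely along each fiber of $(D\times c\Lambda_r)\setminus Z$. The extension is continuous, because a path avoiding $Z$ in one fiber also avoids $Z$ in nearby fibers. This contradicts $p\in Z$. Hence $\rho$ is nontrivial over each $u\times\Lambda_r$, and so each cone $u\times c\Lambda_r$ meets $Z$. This proves $(*)$.

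By Step 1, it follows that if there is a $\mu$-map at $p\in Z$, then $Z$ contains a neighborhood of $p$ in $M$.

{\it Step 4. $Z$ is the closure of its interior in $M$.} Apply Step 2 to any nonempty relatively open subset of $Z$. We must show that $j=\mu$, so suppose $j<\mu$. By $(*)$, near $p$ the set $Z$ is a bi-Lipschitz image of an open subset of $\RR^j$. We may move $p$ to a point of metric differentiability of this parametrization \cite{Kir1994}.

A blow-up of $Z$ at $p$ is then an isometric copy of a $j$-dimensional normed space in $T_pX$. It is a union of lines through the vertex, so it is a linear subspace of the Euclidean factor of $T_pX$. Hence
$$T_pX=\RR^j\times C(\Sigma),\qquad T_pZ=\RR^j\times0,\qquad T_p\Omega=\RR^j\times C(A),$$
with $\dim\Sigma\ge2$ and $A\ne\varnothing$. A $b$-ray from $p$ gives a point of $\Sigma$ at distance $\ge\pi/2$ from $A$. By Lemma \ref{lem:diam}(1), $\Sigma$ is simply connected.

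Since $F|_Z$ is bi-Lipschitz, there is $c>0$ with $\dis_Z\ge cr$ on $\Lambda_r$. For suitable small $r$, the stability embedding into $r^{-1}X$ therefore takes
$$\{(u,v)\in\RR^j\times C(\Sigma):|u|\le2,\ c/2\le|v|\le2\}$$
to a simply connected set which contains $\Lambda_r$ and misses $Z$. This contradicts $(*)$.

{\it Step 5. The case $m\le n-2$.} Suppose $Z\neq\varnothing$. By Steps 3 and 4, $Z$ meets the connected set of regular points of $\Omega$ in a nonempty open and closed subset. Hence $Z=\Omega$.

Choose $p\in\partial\Omega$ such that $T_p\Omega$ is a half-space; almost every boundary point has this property \cite[\S10]{BGP1992}. Then $T_pX=\RR^{m-1}\times C(\Sigma)$ and $T_p\Omega=\RR^{m-1}\times C(\{a\})$. Here $\dim\Sigma=n-m\ge2$, and $\max\dis_a\ge\pi/2$ on $\Sigma$ by Proposition \ref{prop:soul}(3).

The set $0\times\Sigma$ is a regular fiber of the distance map from the points $0,Re_1,\dots,Re_{m-1}$, for large $R$. Lift these points to $\Omega$ at a small scale, and apply Theorem \ref{thm:stab}(2) to $X$ and to $\Omega$. We obtain a fiber $\Lambda\cong\Sigma$ which meets $\Omega$ in one point $z$. This point corresponds to a point $z'\in\Sigma$ close to $a$. By $(*)$ at $z$, the covering $\rho$ is nontrivial over every punctured neighborhood of $z$ in $\Lambda$.

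If $\dim\Sigma=2$, this is impossible, since $\Lambda\setminus z\cong\RR^2$. Let $\dim\Sigma\ge3$. Points close to $a$, other than $a$, have neighborhoods of the form $\RR\times(\text{cone over a connected space})$. These remain simply connected when punctured. So $z'=a$, and $\Sigma_a$ is not simply connected. But then $\Lambda\setminus z$ is simply connected by Lemma \ref{lem:diam}(2), again a contradiction. Thus $Z=\varnothing$.

{\it Step 6. The case $m=n-1$.} Let $\rho$ be a covering of $X\setminus\Omega$. We first extend it across $\Int\Omega$.

For $q\in\Int\Omega$, Lemma \ref{lem:retract} gives $T_qX=T_q\Omega\times\RR$. By Proposition \ref{prop:soul}(3), both normal directions are tangent to $b$-rays. Since $\Int\Omega$ is a homology manifold, it locally separates $X$ into two sides and is the frontier of each. Every nearby point lies on a $b$-ray from its foot point. Taking limits, we see that each $q$ sends a $b$-ray into each side, and hence exactly one. So these rays depend continuously on $q$.

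The space $\Int\Omega=\bigcup_{t>0}\Omega_t$ is simply connected. Hence the rays form a bicollar of $\Int\Omega$, and $\rho$ is trivial on both sides of it. Any bijection between the sheets on the two sides extends $\rho$ to $X\setminus\partial\Omega$.

Choose $p_0\in\partial\Omega$ with an $(n-2)$-map $F$. By Step 1, the circle $\Lambda_r$ meets $\Omega$ in one point. It crosses $\Omega$ there, since $\Omega$ is a graph in the product structure of $(F,\dis_{p_0})$. Choose the bijection so that $\rho$ is trivial over $\Lambda_r$. By $(*)$, the branch set $Z\subset\partial\Omega$ misses $p_0$.

Next, $\partial\Omega$ is a connected homology manifold. Indeed, in the compact quotient it is homeomorphic by stability to $\partial\Omega_t$, which is a regular level in $\Int\Omega$. Also $H_c^{m-1}(\Omega_t)=H_c^{m-1}(S)=0$, so $\{0<\dis_{\partial\Omega}<t\}\cap\Omega$ is connected for all small $t$. Distinct components of $\partial\Omega$ would be a definite distance apart, by cocompactness. So there is only one.

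Suppose $Z\ne\varnothing$. Then its frontier $Z_0$ in $\partial\Omega$ is nonempty. Apply Step 2 to $Z_0$, obtaining $p$ and a $j$-map $F$. By Step 3, $j\ne n-2$. By Step 4, $Z_0$ separates small connected neighborhoods of $p$ in $\partial\Omega$. Since it embeds locally in $\RR^j$, we get $j=n-3$.

Consequently $\Lambda_r\cong\SS^2$, the set $\Lambda_r\cap\partial\Omega$ consists of two points $z_\pm$, and locally $\partial\Omega\cong D\times[-1,1]$. The set $Z_0$ meets each fiber at most once, and it misses $D\times\{\pm1\}$ if $D$ is small. So every point outside $Z_0$ can be joined to $D\times\{1\}$ or $D\times\{-1\}$ without meeting $Z_0$. Therefore exactly one of $z_\pm$, say $z_+$, lies in $Z$. Then $\rho$ is defined, and trivial, over $\Lambda_r\setminus z_+\cong\RR^2$. This contradicts $(*)$ for the $(n-2)$-map $(F,\dis_p)$ at $z_+$. Thus $Z=\varnothing$.
\end{proof}

We need two results from geometric topology.

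\begin{theorem}\label{thm:top}
Let $n\ge5$.
\begin{enumerate}[{\rm (1)}]
\item If $Q$ is compact and $Q\times\RR$ is an $n$-manifold, then $Q\times\RR\cong Q'\times\RR$ for a closed manifold $Q'$. (Resolve $Q$ by \cite[\S2.6]{Qui1982} and apply \cite{Sie1972b}.)
\item If $(W^n;Q_0,Q_1)$ is a compact topological $h$-cobordism, then $W\setminus Q_1\cong Q_0\times[0,1)$ \cite{Con1967}.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of part {\rm(3)} in this case]
At a regular point $p\in S$, both a $b$-ray and a direction of $\Omega$ normal to $S$ give points of $L$. So $\diam L\ge\pi/2$, and $L$ is simply connected by Lemma \ref{lem:diam}(1).

Consider the inclusions
$$B(S,\eps)\setminus S\ \hookrightarrow\ X\setminus S\ \hookleftarrow\ X\setminus\Omega.$$
The preimages of these three sets in the universal cover of $X$ are simply connected. This follows from part (2), van Kampen's theorem and Proposition \ref{prop:pi1}, respectively. On these preimages both inclusions induce isomorphisms in integral homology. For the first this follows by excision, since $B(S,\eps)\to X$ is a homotopy equivalence. For the second it follows by duality, since $S\to\Omega$ lifts to a proper homotopy equivalence. So both inclusions are homotopy equivalences.

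Let $n\ge5$. The two outer sets are products of compact spaces with $\RR$. By Theorem \ref{thm:top}(1), both ends of $X\setminus S$ are collared by closed manifolds. The region between the collars is an $h$-cobordism. By Theorem \ref{thm:top}(2), there is a homeomorphism $X\setminus S\to B(S,\eps)\setminus S$ which is the identity near $S$. Hence $(X,S)\cong(\nu(S),S)$.

Let $n\le4$. If $s=0$, then $X$ is contractible and simply connected at infinity. So $X\cong\RR^n$, by \cite{SY2000} for $n=3$ and by \cite{Fre1982} for $n=4$.

There remains $n=4$, $s=1$. The soul lifts to a line, so the universal cover splits as $\RR\times Y^3$. The factor $Y$ is contractible. It is a homology manifold, so its spaces of directions are $2$-spheres. Thus $Y\cong\RR^3$ by \cite{SY2000}. Both $(X,S)$ and $(\nu(S),S)$ are now mapping tori of homeomorphisms of $(\RR^3,0)$. Such a homeomorphism is isotopic, fixing $0$, to the identity or to a reflection. Since $X$ is orientable exactly when $B(S,\eps)$ is, the two pairs are homeomorphic.
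\end{proof}

The three cases cover all types, so the Main Theorem is proved.

\begin{proof}[Proof of Corollary \ref{cor:nice}]
By part (1), $\Sigma_pX$ is the spherical join $\Sigma_pS*L$. Taking spaces of directions repeatedly at points of the first factor, we see that $L$ is an iterated space of directions of $X$. This settles the topologically nice case.

Let $X$ be topologically regular with $n\le5$. If $s=0$, then $L=\Sigma_pX$. If $k\le3$, then $L$ is a homology manifold of dimension $\le2$ with the homology of a sphere, hence a sphere. If $s=1$ and $k=4$, then $L$ is a $3$-manifold whose suspension is $\SS^4$. So $L$ is simply connected, and $L\cong\SS^3$ by the Poincar\'e conjecture.
\end{proof}

\end{document}
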